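\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\def\Dscr{{\mathcal D}}
\def\Oscr{{\mathcal O}}
\def\Kscr{{\mathcal K}}
\def\Mscr{{\mathcal M}}
\def\Pscr{{\mathcal P}}
\def\AA{{\mathbb A}}
\def\ZZ{{\mathbb Z}}
\def\mm{{\mathfrak m}}
\def\nn{{\mathfrak n}}
\def\pp{{\mathfrak p}}
\def\qq{{\mathfrak q}}
\def\Spec{\operatorname{Spec}}
\def\Ext{\operatorname{Ext}}
\def\ad{\operatorname{ad}}
\def\r{\rightarrow}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{On the $p$-support of non-holonomic $\Dscr$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$p$-support, involutivity, Gabber's theorem, Kac--Weisfeiler conjecture}
\subjclass{16S32}
\begin{document}
\begin{abstract}
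We prove a form of Gabber's theorem in finite and mixed characteristic: if the Poisson bracket has rank $2s$ on the conormal space of a component of the support of a flat module, then $p^s$ divides the multiplicity of that component. It follows that the symplectic form has rank at most $4m$ on the generic $p$-support of any coherent $\Dscr$-module of dimension $n+m$ on an $n$-fold. For $m=0$ this is Bitoun's theorem. Using supersingular elliptic curves we show that $4m$ is optimal if $p$ is only required to be large compared to the multiplicity. In particular, for non-holonomic modules no such requirement implies involutivity.
\end{abstract}
\maketitle

\section{Introduction}
Let $N$ be a coherent $\Dscr$-module on a smooth affine variety $X$ of dimension $n$ in characteristic zero. Its singular support is involutive, whatever its dimension \cite{Gabber}. By reducing $N$ to a field $k$ of characteristic $p$ one obtains a second subvariety, the \emph{$p$-support} of Kontsevich \cite{Ko}, which lies in $T^\ast(X_k)^{(1)}$.

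\medskip

The first two conjectures in \cite{Ko} say that the $p$-support has degree $O(p^m)$ if $\dim N=n+m$, and that it is Lagrangian if $m=0$. Both were proved by Bitoun \cite{Bitoun}. Shorter proofs of involutivity were found by Van den Bergh \cite{VdB} and Etingof \cite{Etingof}. These take a trace and then divide by a multiplicity, which for $m=0$ is less than $p$. If $m>0$ then the multiplicity may be divisible by $p$ for all $p$, and the trace says nothing. Bitoun's proof also needs $m=0$, since it uses that the degree is bounded.

In this note we treat arbitrary $m$. For a component $Z$ of the $p$-support let $2s(Z)$ be the rank of the Poisson bracket on its generic conormal space. So $Z$ is involutive if and only if $s(Z)=0$. For $X=\AA^n$ we prove (Theorem \ref{main})
\begin{equation}\label{ineq}
\sum_{\dim Z=n+m}p^{s(Z)}\deg Z\le e\,p^m
\end{equation}
where $e$ is the Bernstein multiplicity. This holds for every prime and every lattice, and it combines the two conjectures in one inequality. For $p>e$ it gives $s(Z)\le m$. Equivalently: the symplectic form has rank at most $4m$ on $Z$.

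By analogy with the singular support one would expect $s(Z)=0$ for $p>e$. \emph{This is false.} For every $p\ge 5$ we construct a module on $\AA^3$ with $m=1$ and $e\le 3072$ whose $p$-support is not involutive (Theorem \ref{example}). Products of such modules have $s(Z)=m$. The construction involves an isogeny of degree $p$, so the module depends on $p$. We do not know whether the $p$-support of a \emph{fixed} non-holonomic module is involutive for almost all $p$. In that situation we only prove the bound on the rank (Theorem \ref{generic}).

\medskip

Our main tool is an extension of Gabber's theorem (Theorem \ref{gabber}). For a flat module over a deformation of any commutative ring, the multiplicity along a component $Z$ of the support is divisible by $p^{s(Z)}$. That it is divisible by $p$ if $s(Z)>0$ follows from Gabber's proof, as was observed in \cite{VdB}. At the other extreme, when $Z$ is a closed point and the deformation is over $k[[h]]$, the statement is of Kac--Weisfeiler type. Under additional hypotheses such results are due to Premet \cite{Premet}, Premet and Skryabin \cite{PS} and Tikaradze \cite{Tikaradze}. We need components of arbitrary dimension, in mixed characteristic. The proof uses no traces, but unlike Gabber's it needs the deformation to all orders.

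\section{The $p$-support of a coherent $\Dscr$-module}
Below $k$ is an algebraically closed field of characteristic $p$ and $W$ is its ring of Witt vectors. Differential operators are crystalline, and $A_n(R)=\Dscr(\AA^n_R)$ is the Weyl algebra. We will use the following two results.
\begin{theorem}\cite{BMR}
If $X/k$ is smooth and affine of dimension $n$ then $\Dscr(X)$ has center $\Oscr(T^\ast(X)^{(1)})$, over which it is Azumaya of rank $p^{2n}$. The fiberwise linear function defined by a vector field $\partial$ is $\partial^p-\partial^{[p]}$.
\end{theorem}
\begin{lemma}\label{bkk}\cite{BKK}, \cite[Lemma 3.3]{VdB}
Let $a,b$ be central in $A_n(k)$, with liftings $\tilde a,\tilde b\in A_n(W)$. Then $p^{-1}[\tilde a,\tilde b]$ reduces to the canonical Poisson bracket $\{a,b\}$, up to a universal sign.
\end{lemma}
The $p$-support of a $\Dscr(X)$-module is its reduced support over the center. By the $p$-support of an $A_n(W)$-module $M$ we mean that of $M_k=M/pM$.

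Let $Z\subset T^\ast(X)^{(1)}$ be irreducible with ideal $I$. The Poisson bracket induces an alternating form on $I/I^2\otimes k(Z)$, whose rank we denote by $2s(Z)$. Its kernel is isomorphic to the kernel of the symplectic form $\omega$ on the generic tangent space of $Z$. Hence
\begin{equation}\label{rank}
\operatorname{rank}(\omega|_Z)=2(\dim Z-n)+2s(Z).
\end{equation}
For $X=\AA^n$ we write $\deg Z$ for the degree of $Z$ in the coordinates $x_i^p,\partial_i^p$. Recall that a module over a Weyl algebra has dimension $d$ and multiplicity $e$ if its Hilbert function for the Bernstein filtration is asymptotic to $ej^d/d!$.

\begin{theorem}\label{main}
Let $M\neq 0$ be a finitely generated $A_n(W)$-module without $p$-torsion. Assume that $M[1/p]$ has dimension $n+m$ and multiplicity $e$. Then the $p$-support of $M$ has dimension at most $n+m$, and its components of dimension $n+m$ satisfy \eqref{ineq}.
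\end{theorem}
\begin{proof}
We first repeat Bitoun's comparison of Hilbert functions. Put $d=n+m$ and let $F_jM$ be the Bernstein filtration defined by a finite set of generators. Each $F_jM$ is a finite free $W$-module. So its image $F_jM_k$ in $M_k$ has dimension at most $ej^d/d!+O(j^{d-1})$.

Let $C$ be the center of $A_n(k)$, filtered by degree in the $x_i^p,\partial_i^p$. Choose $j_0$ such that $V=F_{j_0}M_k$ generates $M_k$ over $C$. Then $C_{\le i}V\subset F_{pi+j_0}M_k$. Hence the $p$-support has dimension at most $d$ and
\begin{equation}\label{hilbert}
\sum_{\dim Z=d}l_Z\deg Z\le e\,p^{d}
\end{equation}
where $l_Z$ is the length of the $C$-module $M_k$ at the generic point of $Z$. By Proposition \ref{divisible} below, $l_Z$ is divisible by $p^{n+s(Z)}$.
\end{proof}

In particular a component of dimension $n+m$ and degree larger than $ep^{m-1}$ is involutive. The failure of involutivity is also controlled by the Brauer class.
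\begin{corollary}\label{index}
Assume in addition that $p>e$. Let $Z$ be a component of dimension $n+m$ and let $p^a$ be the index of the central simple algebra $A_n(k)\otimes_Ck(Z)$. Then
\[
s(Z)\le a\le m.
\]
\end{corollary}
\begin{proof}
We have $l_Z=\ell p^{n+a}$, where $\ell$ is the length of $M_k$ over $A_n(k)$ after localizing at the generic point of $Z$. So $M_k$ has a filtration in which at least $\ell$ quotients have dimension $n+m$. Bernstein multiplicities are positive integers and they are additive. Thus $\ell\le e<p$, and Proposition \ref{divisible} gives $s(Z)\le a$. From \eqref{hilbert} we get $p^a\le ep^m<p^{m+1}$.
\end{proof}

Now let $X$ be smooth and affine of dimension $n$ over a field $K$ of characteristic zero, and let $N$ be a finitely generated $\Dscr(X)$-module of dimension $n+m$. As in \cite{Ko} choose a model $(X_R,N_R)$ over a finitely generated subring $R\subset K$.
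\begin{theorem}\label{generic}
After replacing $\Spec R$ by a dense open subset the following holds for every homomorphism $R\r k$. Every component $Z$ of the $p$-support of $N_R\otimes_Rk$ satisfies
\[
s(Z)\le \dim Z-n\le m.
\]
In particular $\omega|_Z$ has rank at most $4m$.
\end{theorem}
\begin{proof}
Take the direct image under a closed embedding of $X$ in an affine space. This does not change $m$. It replaces $Z$ by its inverse image under the smooth map which restricts covectors to $X$ \cite[\S2.4]{Bitoun}. So $\dim Z-n$ and the rank of $\omega|_Z$ are unchanged, and by \eqref{rank} so is $s(Z)$. Thus we may assume $X=\AA^n$.

The module $N$ has a finite filtration with pure quotients, which by generic freeness spreads out to a filtration with $R$-flat quotients. So we may assume that $N$ is pure, of dimension $d=2n-c$. Then $N$ embeds in $\Ext^c(N',A_n(K))$, where $N'=\Ext^c(N,A_n(K))$ has dimension $d$ \cite[App.\ IV]{Bjork}. After shrinking $\Spec R$ we may assume that $R$ is smooth over $\ZZ$, that $N_R$ and $N'_R$ have good filtrations with $R$-free associated graded modules, and that the embedding induces embeddings
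\[
N_k\subset\Ext^c(N'_k,A_n(k))
\]
on all fibers (for the base change of $\Ext$ see \cite[\S3.3]{Bitoun}). Now $N'_k$ is supported in codimension $\ge c$ and $A_n(k)$ is Azumaya over a regular ring. So all associated primes of the right hand side have codimension $c$. Hence every $Z$ has dimension $d$.

Invert the primes which do not exceed the multiplicity of $N$. By smoothness $R\r k$ lifts to $R\r W$, and we apply Corollary \ref{index} to $N_R\otimes_RW$.
\end{proof}

\section{Multiplicities of the $p$-support}
By a \emph{deformation} we mean a ring $B$ with a central non-zero divisor $h$ and an integer $c\ge 1$ such that $[B,B]\subset h^cB$. Then $\bar B=B/hB$ is commutative and
\[
\{\bar a,\bar b\}=h^{-c}[a,b]\bmod h
\]
is a Poisson bracket on it. The proof of the next result follows the reduction in \cite[\S4]{VdB}. However we work at a closed point, since at the generic point of $Z$ the Azumaya algebra need not split.
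\begin{proposition}\label{divisible}
Let $M$ be a finitely generated $A_n(W)$-module without $p$-torsion and let $Z$ be any component of its $p$-support. Then $l_Z$ is divisible by $p^{n+s(Z)}$.
\end{proposition}
\begin{proof}
Let $z$ be a smooth closed point of $Z$. The ring $A_n(W/p^i)$ is finite over the central subring generated by $W/p^i$ and the $x_j^{p^i},\partial_j^{p^i}$. The spectrum of this subring is homeomorphic to $\Spec C$. So we may complete $A_n(W/p^i)$ and $M/p^iM$ at $z$, and then take the inverse limit over $i$. Completion is exact. Hence we obtain a ring $\hat A$ and a module $\hat M$ which are $p$-adically complete, have no $p$-torsion, and reduce to the completions of $A_n(k)$ and $M_k$.

Put $r=p^n$. Since $k$ is algebraically closed, $\hat A/p\hat A\cong M_r(\hat C)$. Lifting matrix units gives $\hat A=M_r(B)$ and $\hat M=N^{r}$, where $B$ is a deformation of $\hat C$ with $h=p$, $c=1$, and $N$ is a $B$-module without $p$-torsion. The expression in Lemma \ref{bkk} does not depend on the liftings in $\hat A$, so it may be computed with scalar matrices. Thus the bracket on $\hat C$ restricts on $C$ to the canonical one, up to sign.

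The ideal of $Z$ generates a prime ideal $\pp$ in $\hat C$, and $N/pN$ has length $l_Z/r$ at $\pp$. It remains to apply Theorem \ref{gabber} below.
\end{proof}

\section{Gabber's theorem in finite characteristic}
\begin{theorem}\label{gabber}
Consider the following data.
\begin{itemize}
\item $(B,h,c)$ is a deformation and $N$ is a $B$-module without $h$-torsion.
\item $\pp$ is a prime ideal of $\bar B$, with residue field $\kappa$, such that $(N/hN)_\pp$ has finite length $b$.
\item $\bar f_1,\ldots,\bar f_{2s}$ are elements of $\pp$ such that $\det(\{\bar f_i,\bar f_j\})\notin\pp$, with $s\ge 1$.
\end{itemize}
If $\kappa$ has characteristic $p$ then $p^s$ divides $b$. If $\kappa$ has characteristic zero then $b=0$.
\end{theorem}
The last assertion is the involutivity of the support, for which the argument below gives another proof. The idea is to divide the $f_i$ by the largest possible fractional power of $h$. Then either a Weyl algebra appears, or the length drops. In the second case each factor $p$ lost from the bracket is regained from an inseparable extension of $\kappa$. The use of lattice chains and maximal slopes is borrowed from the theory of fundamental strata \cite{Bushnell} and from the usual proof of the Levelt--Turrittin theorem.

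\begin{proof}
We use induction on $b$, for all deformations at once. Assume $b>0$. By Lemma \ref{localize} we may assume that $B$ is $h$-adically complete and that $\bar B$ is local with maximal ideal $\pp$. Then $B$ is local. Let $\mm$ be its maximal ideal.

A \emph{lattice} is a $B$-submodule $L$ of $N[1/h]$ with $h^rN\subset L\subset h^{-r}N$ for some $r$. For every lattice $L/hL$ has length $b$. For a lifting $f=(f_1,\ldots,f_{2s})$ of $\bar f$ to $B$ let $J_f\subset\mm$ be the two-sided ideal generated by the $f_i$. Write $[f_i,f_j]=h^cc_{ij}$. Some $c_{ij}$ is a unit, so $h^c\in J_f^2$.

\medskip

\emph{Step 1: slopes.} Call $u/w$, with $u,w\ge1$, a \emph{slope} of $f$ if $J_f^wL\subset h^uL$ for some lattice $L$. For example $1/b$ is a slope. From $h^{cw}L\subset J_f^{2w}L\subset h^{2u}L$ we get
\begin{equation}\label{half}
2u\le cw.
\end{equation}
Given $u,w,L$ put
\[
L_i=\sum_{j\ge0,\ l\in\ZZ,\ ju+lw\ge i}h^lJ_f^jL.
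\]
The terms with $j<w$ suffice, so the $L_i$ are lattices. They satisfy
\begin{equation}\label{chain}
L_{i+1}\subset L_i,\qquad hL_i=L_{i+w},\qquad J_fL_i\subset L_{i+u}.
\end{equation}
We claim that $f$ has a slope $u'/w'\ge u/w$ with $w'\le b$. Refine $(L_i)$ to a decreasing chain $(\Lambda_\nu)_{\nu\in\ZZ}$ with simple quotients, such that $\Lambda_0=L_0$ and $h\Lambda_\nu=\Lambda_{\nu+b}$. Let $\varphi(\nu)$ be the largest integer with $J_f\Lambda_\nu\subset\Lambda_{\varphi(\nu)}$. It exists since $h^c\in J_f$. The function $\varphi$ is non-decreasing, $\varphi(\nu)>\nu$ and $\varphi(\nu+b)=\varphi(\nu)+b$. The induced map on $\ZZ/b$ has a periodic point. So there are $\nu\ge0$, $u'\ge 1$ and $w'\le b$ with $\varphi^{w'}(\nu)=\nu+u'b$, and $u'/w'$ is a slope. By \eqref{chain} we have $\varphi^w(0)\ge ub$. Therefore
\[
\nu+rwu'b=\varphi^{rww'}(\nu)\ge\varphi^{rww'}(0)\ge rw'ub
\]
for all $r\ge 1$, which proves the claim.

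By the claim and \eqref{half} there is a largest element among the slopes of all liftings $f$. We fix $f,u,w$ realizing it, together with a chain as in \eqref{chain}.

\medskip

\emph{Step 2: rescaling.} Let $t$ be a central variable. In $B[h^{-1},t^{\pm1}]$ put
\[
T=ht^{-w},\qquad g_i=f_it^{-u}
\]
and let $B_1$ be the subring generated by $B$, $t$, $T^{\pm1}$ and the $g_i$. Then $N_1=\bigoplus_iL_it^{-i}$ is a $B_1$-module without $t$-torsion, and
\begin{equation}\label{comm}
[B,B]\subset t^{cw}B_1,\qquad [B,g_i]\subset t^{cw-u}B_1,\qquad [g_i,g_j]=t^{cw-2u}T^cc_{ij}.
\end{equation}
Consider the graded module
\[
G=N_1/tN_1=\bigoplus_iL_i/L_{i+1}.
\]
On $G$ the operator $T$ is invertible of degree $w$, and the $g_i$ have degree $u$ and commute with $B$. We have $\mm^bG=0$. The quotients $G_j=\mm^jG/\mm^{j+1}G$ are graded, and hence free, modules over $\kappa[T^{\pm1}]$. Their ranks add up to the length of $L_0/L_w$, which is $b$. So the $g_i$ act on the $b$-dimensional $\kappa(T)$-vector space
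\[
G'=\bigoplus_jG_j\otimes_{\kappa[T^{\pm1}]}\kappa(T).
\]
If $2u=cw$ then by \eqref{comm} this is an action of the Weyl algebra $A_s(\kappa(T))$, since the alternating matrix $(c_{ij})$ is invertible modulo $\mm$. In characteristic $p$ this algebra is Azumaya of rank $p^{2s}$, so $p^s$ divides $b$. In characteristic zero it has no non-zero finite dimensional modules. Thus we are done in this case.

\medskip

\emph{Step 3: the induction.} Assume now $c_1=cw-2u>0$. Then $(B_1,t,c_1)$ is a deformation. The ring $\bar B_1=B_1/tB_1$ is a quotient of $P=\bar B[T^{\pm1},X_1,\ldots,X_{2s}]$ through $X_i\mapsto g_i$. Since $cw-u>c_1$ the elements of $\bar B$ have zero bracket with everything, and so does $T$. Hence for $F,F'\in P$
\begin{equation}\label{bracket}
\{F(g),F'(g)\}=T^c\sum_{i,j}c_{ij}\frac{\partial F}{\partial X_i}(g)\frac{\partial F'}{\partial X_j}(g).
\end{equation}
Let $\nn$ run through the maximal ideals of $\kappa(T)[X_1,\ldots,X_{2s}]$ in the support of $G'$. Let $\kappa_\nn$ be the residue field, $d_\nn=[\kappa_\nn:\kappa(T)]$, and let $b_\nn$ be the length of $G'_\nn$. Then
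\[
b=\sum_\nn b_\nn d_\nn.
\]
The localization of $G$ at the inverse image of $\nn$ in $P$ has length $b_\nn>0$. So this inverse image defines a prime ideal $\qq$ of $\bar B_1$, with residue field $\kappa_\nn$, such that $G_\qq$ has length $b_\nn$. Consider the conormal sequence
\[
\nn/\nn^2\r\bigoplus_i\kappa_\nn\,dX_i\r\Omega_{\kappa_\nn/\kappa(T)}\r0
\]
and let $r_\nn$ be the dimension of its last term. In characteristic $p$ we have $p^{r_\nn}=[\kappa_\nn:\kappa(T)\kappa_\nn^p]$, which divides $d_\nn$. In characteristic zero $r_\nn=0$. A non-degenerate alternating form of rank $2s$ has rank at least $2(s-r_\nn)$ on a subspace of codimension $r_\nn$. So if $r_\nn<s$ then, by \eqref{bracket} and after clearing denominators, $\qq$ contains $2(s-r_\nn)$ elements whose matrix of brackets has determinant outside $\qq$.

Suppose that $b_\nn<b$ for all $\nn$. Then the induction hypothesis applies to $(B_1,N_1,\qq)$. In characteristic zero it contradicts $b_\nn>0$. In characteristic $p$ it shows that $p^{s-r_\nn}$ divides $b_\nn$ whenever $r_\nn<s$. Thus $p^s$ divides every $b_\nn d_\nn$, and hence it divides $b$.

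\medskip

\emph{Step 4: the remaining case does not occur.} Suppose that $b_\nn=b$ for some $\nn$. Then $\nn$ is unique and $d_\nn=1$. So $g_i$ has a single eigenvalue $a_i\in\kappa(T)$ on $G'$. Its determinant $a_i^b$ is homogeneous of degree $ub$ in $\kappa[T^{\pm1}]$. It follows that $a_i=\alpha_iT^{u/w}$ with $\alpha_i\in\kappa$, where $\alpha_i=0$ unless $w$ divides $u$.

If $w$ divides $u$ put $f'_i=f_i-h^{u/w}\tilde\alpha_i$, with $\tilde\alpha_i\in B$ lifting $\alpha_i$. Otherwise put $f'_i=f_i$. Then $f'$ is again a lifting of $\bar f$. The $f'_it^{-u}$ lie in $B_1$ and act nilpotently on every $G_j$, hence on $G$. As $\bar B_1$ is commutative there is an $r\ge 1$ such that $J_{f'}^rL_i\subset L_{i+ru+1}$ for all $i$. Therefore
\[
J_{f'}^{rw}L_0\subset h^{ru+1}L_0
\]
and $(ru+1)/rw$ is a slope of $f'$. This contradicts the maximality of $u/w$.
\end{proof}

\begin{remark}
No finiteness or regularity is required of $\bar B$. By taking Rees rings the theorem applies to the characteristic cycle of a module over any filtered ring with commutative associated graded ring.
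\end{remark}
\begin{remark}
Here is how Premet's theorem \cite{Premet} for a nilpotent character $\chi$ fits in. Let $\mathfrak g=\bigoplus\mathfrak g_i$ be a finite dimensional graded restricted Lie algebra such that $\chi$ vanishes on $\mathfrak g_i$ for $i\neq-2$. Let $V$ be a finite dimensional module with $p$-character $\chi$. Letting $x\in\mathfrak g_i$ act on $V((h))$ by $h^{i+2}x$ we obtain a module over the deformation of $S\mathfrak g$ with relations $xy-yx=h^2[x,y]$. On it $x^p-h^{2p-2}x^{[p]}$ acts by $\chi(x)^p$. So there is a stable $k[[h]]$-lattice, and its reduction is supported at $\chi$. Hence $p^s$ divides $\dim V$, where $2s$ is the rank of $\chi([-,-])$.
\end{remark}

\section{A $p$-support which is not involutive}
Etingof has given liftable connections of rank $p$ whose $p$-support is not Lagrangian \cite[\S2.3]{Etingof}. In the holonomic case this cannot happen with multiplicity less than $p$. We now show that for $m>0$ it can.
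\begin{theorem}\label{example}
For every $p\ge5$ there is a cyclic $A_3(W)$-module $M$ without $p$-torsion such that $M[1/p]$ has dimension $4$ and multiplicity at most $3072$, and such that the $p$-support of $M$ has a component $Z$ with $\dim Z=4$ and $s(Z)=1$.

The external power $M^{\boxtimes m}$ is a module on $\AA^{3m}$ of dimension $3m+m$ and multiplicity at most $(4m)!\,128^m$. Its $p$-support has a component of dimension $4m$ with $s=m$. So Corollary \ref{index} is sharp for every $m$ and all large $p$.
\end{theorem}
The construction rests on a known feature of superspecial surfaces: a line bundle may have zero Chern class in Hodge cohomology but not in de Rham cohomology (see \cite{Ogus}). We cancel the curvature of such a line bundle against the commutator in $A_1$.

\begin{proof}
Let $E_k$ be a supersingular elliptic curve and let $\psi_k:E_k\r E'_k$ be its relative Frobenius. The universal deformation ring of this isogeny is $W[[t_1,t_2]]/(t_1t_2-p)$ \cite[Ch.\ V, \S1]{DR}. So it lifts to an isogeny $\psi:E\r E'$ over $W[p^{1/2}]$. Write $E$ as $y^2=x^3+a_4x+a_6$ with origin $o$. Put $\alpha=dx/y$ and let $\partial$ be the dual vector field. The same data on $E'$ are denoted with a prime. Put
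\[
Y=E\times E',\qquad L=(\psi\times1)^\ast\Pscr
\]
where $\Pscr$ is the Poincar\'e bundle on $E'\times E'$.

\medskip

\emph{A connection on $L_k$.} The de Rham Chern class of $\Pscr_k$ is $\alpha'\otimes\eta'-\eta'\otimes\alpha'$ for a suitable basis $\alpha',\eta'$ of $H^1_{\mathrm{dR}}(E'_k)$. The map $\psi_k^\ast$ on $H^1_{\mathrm{dR}}$ has kernel $k\alpha'$. By supersingularity its image is $k\alpha$. So the Chern class of $L_k$ is a non-zero multiple of $\alpha\wedge\alpha'$. Its image in $H^1(Y_k,\Omega^1)$, which is the Atiyah class, is zero. Hence $L_k$ has a regular connection $\nabla$, and the curvature of $\nabla$ is $\gamma\,\alpha\wedge\alpha'$ with $\gamma\in k^\ast$.

Again by supersingularity $\partial^{[p]}=0$ and $\partial^{\prime[p]}=0$. So $\nabla_\partial^p$ and $\nabla_{\partial'}^p$ are $\Oscr$-linear endomorphisms of $L_k$. As $Y_k$ is proper they are constants, say $\lambda$ and $\lambda'$.

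\medskip

\emph{Lifting the connection.} Consider the following sheaves of relative forms on $Y$.
\begin{align*}
\Kscr^1&=\bigl(\Omega_E(2o)\boxtimes\Oscr_{E'}(o')\bigr)\oplus\bigl(\Oscr_E(o)\boxtimes\Omega_{E'}(2o')\bigr)\\
\Kscr^2&=\Omega_E(2o)\boxtimes\Omega_{E'}(2o')
\end{align*}
We have $\Omega^1_Y\subset\Kscr^1$, $d\Kscr^1\subset\Kscr^2$ and $H^1(Y,\Kscr^1)=0$. So the connections $L\r L\otimes\Kscr^1$ form a non-empty torsor under $H^0(Y,\Kscr^1)$, and this group surjects onto $H^0(Y_k,\Kscr^1_k)$. Thus $\nabla$ lifts to such a connection, which we also denote by $\nabla$. Its curvature lies in $H^0(Y,\Kscr^2)$. So it is of the form
\[
\Theta=(\gamma_{00}+\gamma_{10}x+\gamma_{01}x'+\gamma_{11}xx')\,\alpha\wedge\alpha'
\]
where $\gamma_{00}$ lifts $\gamma$ and the other coefficients are divisible by $p^{1/2}$.

Now extend scalars to $O=W[\pi]$ with $\pi^2=p^{1/2}$. We may write $\gamma_{11}-\gamma_{10}\gamma_{01}/\gamma_{00}=\pi\delta$ with $\delta\in\pi O$. The forms
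\[
\beta_1=(\gamma_{00}+\gamma_{10}x)\alpha+\pi x'\alpha',\qquad
\beta_2=(1+\gamma_{01}\gamma_{00}^{-1}x')\alpha'-\delta x\alpha
\]
are closed and satisfy $\beta_1\wedge\beta_2=\Theta$. Modulo $\pi$ they become $\gamma\alpha$ and $\alpha'$.

\medskip

\emph{The module.} Let $Y^\circ$ be the complement of the divisor $D=E[2]\times E'+E\times E'[2]$. Let $u,v$ be generators of $A_1(O)$ with $[v,u]=1$, and put
\[
\Mscr=\Gamma(Y^\circ,L)\otimes_OA_1(O).
\]
The right multiplications $R_u,R_v$ satisfy $[R_v,R_u]=-1$. Hence the connection
\[
\widetilde\nabla=\nabla+\beta_1R_v+\beta_2R_u
\]
has curvature $\Theta-\beta_1\wedge\beta_2=0$. It commutes with left multiplication by $A_1(O)$. So $\Mscr$ is a module over $\Dscr(Y^\circ)\otimes A_1(O)=\Dscr(Y^\circ\times\AA^1)$.

On $\Mscr/\pi\Mscr$ we have $\widetilde\nabla_\partial=\nabla_\partial+\gamma R_v$ and $\widetilde\nabla_{\partial'}=\nabla_{\partial'}+R_u$, and in both sums the two terms commute. Taking $p$-th powers we find that $\Mscr/\pi\Mscr$ is killed by the central elements
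\[
f_1=\partial^p-\lambda-\gamma^pv^p,\qquad f_2=\partial^{\prime p}-\lambda'-u^p.
\]
They define a smooth subvariety $Z^\circ\cong (Y_k^\circ)^{(1)}\times\AA^2$ of the twisted cotangent bundle, over which $\Mscr/\pi\Mscr$ is locally free. Since $\partial$ and $\partial'$ commute,
\[
\{f_1,f_2\}=\pm\gamma^p\neq0.
\]
So $\omega$ has rank $4$ on $Z^\circ$.

The map $(x,x',u):Y^\circ\times\AA^1\r\AA^3$ is \'etale. It makes $\Mscr$ into an $A_3(W)$-module and it induces an \'etale symplectic map of twisted cotangent bundles. Let $Z$ be the closure of the image of $Z^\circ$. Then $\dim Z=4$ and $\omega|_Z$ has rank $4$, so $s(Z)=1$ by \eqref{rank}. Choose $\mu\in\Mscr\setminus\pi\Mscr$ and put
\[
M=A_3(W)\mu\subset\Mscr.
\]
This module has no $p$-torsion. The image of $\mu$ in $\Mscr/\pi\Mscr$ generates a quotient of $M_k$, and its annihilator in $C$ is the ideal of $Z$. Hence $Z$ lies in the $p$-support of $M$.

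\medskip

\emph{The multiplicity.} Filter $\Mscr$ by
\[
F_j=\Gamma(Y,L(2jD))\otimes_OA_1(O)_{\le j}.
\]
Multiplication by $x$ raises the pole order along $o\times E'$ by two. The derivation $\partial/\partial x$ acts as $y^{-1}\widetilde\nabla_\partial$. Here $\widetilde\nabla_\partial$ raises pole orders by at most two along $o\times E'$ and $E\times o'$, where $y^{-1}$ has no pole. Along the other components of $D$ each of the two factors raises them by at most one. The same applies to $x'$. So the six generators of $A_3(W)$ map $F_j$ into $F_{j+1}$.

The divisor $D$ is ample with $D^2=32$. By Riemann--Roch the $O$-rank of $\Gamma(Y,L(2jD))$ is asymptotic to $64j^2$, whatever the degree of $L$. So the $W$-rank of $F_j$ is asymptotic to $4\cdot64j^2\cdot j^2/2=128j^4$. Thus $M[1/p]$ has dimension at most $4$. By Theorem \ref{main} its dimension is exactly $4$ and $Z$ is a component of the $p$-support. Its multiplicity is at most $4!\cdot128=3072$.

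Finally the Hilbert function of $M^{\boxtimes m}[1/p]$ is asymptotically at most $(128j^4)^m$, and the $p$-support of $M^{\boxtimes m}$ contains $Z^m$, for which $s=m$.
\end{proof}

\appendix
\section{Localization of deformations}
The following construction is standard (compare \cite{Gabber}). We include a proof since our rings are not assumed to be noetherian.
\begin{lemma}\label{localize}
Let $(B,h,c)$ be a deformation, $N$ a $B$-module without $h$-torsion and $\pp$ a prime ideal of $\bar B$. Then there are an $h$-adically complete deformation $(B',h,c)$, a homomorphism $B\r B'$ and a $B'$-module $N'$ without $h$-torsion such that $B'/hB'=\bar B_\pp$ and $N'/hN'=(N/hN)_\pp$.
\end{lemma}
\begin{proof}
Let $\Sigma\subset B$ be the inverse image of $\bar B\setminus\pp$. For $\sigma\in\Sigma$ we have $(\ad\sigma)^i=0$ on $B/h^iB$. So in this ring
\[
\sigma^ia=\sum_{j<i}\binom ij(\ad\sigma)^j(a)\,\sigma^{i-j}.
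\]
This shows that $\sigma^ia$ is a left multiple of $\sigma$, and that it vanishes if $a\sigma=0$. Hence $\Sigma$ is a left denominator set in $B/h^iB$. Put
\[
B'=\varprojlim\Sigma^{-1}(B/h^iB),\qquad N'=\varprojlim\Sigma^{-1}(N/h^iN).
\]
The sequences
\[
0\r N/h^iN\xrightarrow{h^j}N/h^{i+j}N\r N/h^jN\r0
\]
remain exact after localization, and also in the limit over $i$ since the transition maps are surjective. So $N'$ has no $h$-torsion and $N'/h^jN'=\Sigma^{-1}(N/h^jN)$. The same holds for $B'$. In particular $B'/h^cB'$ is commutative.
\end{proof}

\end{document}
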